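\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\RR{\mathbb R}
\def\FF{\mathbb F}\def\bA{\mathbb A}\def\PP{\mathbb P}
\def\cO{\mathcal O}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cU{\mathcal U}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fr{\mathfrak r}
\DeclareMathOperator\CH{CH}\DeclareMathOperator\Sel{Sel}\DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\Gal{Gal}\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\End{End}
\DeclareMathOperator\tr{tr}\DeclareMathOperator\nrd{nrd}\DeclareMathOperator\Fr{Frob}
\DeclareMathOperator\dv{div}\DeclareMathOperator\N{N}

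\title[Zero-Cycles on Products of Elliptic Curves]{Zero-Cycles on Products of Elliptic Curves over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Bloch and Beilinson says that the Albanese kernel of a smooth projective variety over a number field is torsion. We prove it for $E_1\times E_2$ when $E_1,E_2$ are elliptic curves over $\QQ$ with rational $2$-torsion, a generic independence condition holds, and the denominators of their $j$-invariants share a prime. The result is unconditional, covers closed points of all degrees, and assumes nothing about ranks. It gives abelian and K3 surfaces over $\QQ$ whose Chow groups of zero-cycles have finite rank. The proof moves an arbitrary zero-cycle until it is supported on Heegner points over totally real fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a number field $k$, and let $\CH_0(X)_0$ be its group of zero-cycles of degree $0$ modulo rational equivalence. The kernel $T(X)$ of the Abel--Jacobi map
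\[\CH_0(X)_0\to \mathrm{Alb}(X)(k)\]
is called the Albanese kernel. Bloch~\cite{bloch} and Beilinson~\cite{beilinson} conjectured that it is torsion.

If $X=E_1\times E_2$ is a product of elliptic curves, each point $(P,Q)$ gives an element
\[\{P,Q\}=[(P,Q)]-[(P,0)]-[(0,Q)]+[(0,0)]\]
of the Albanese kernel over its field of definition. This symbol is bilinear. Love~\cite{love} calls the pair $E_1,E_2$ \emph{clean} if the symbols of $k$-points generate a finite group. The conjecture asks for more, since $T(X)$ also contains the traces of symbols from all finite extensions of $k$. We prove that all of $T(X)$ is torsion for the following pairs.

\begin{defn}\label{def:adm}
Let $k$ be a totally real field, and let
\[E_i:y^2=x(x-a_i)(x-b_i),\qquad a_i,b_i\in\QQ,\quad 0<a_i<b_i.\]
The pair $E_1,E_2$ is \emph{admissible over $k$} if
\begin{enumerate}
\item[(i)] $a_1,\ b_1,\ b_1-a_1,\ a_2,\ b_2,\ b_2-a_2$ are independent in $k^\times/k^{\times2}$, and
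\item[(ii)] some prime divides the denominators of both $j(E_1)$ and $j(E_2)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{main}
If $E_1,E_2$ is admissible over $k$, then $T((E_1\times E_2)_k)$ is torsion. Thus the Abel--Jacobi map is an isomorphism
\[\CH_0((E_1\times E_2)_k)_0\otimes\QQ\cong(E_1(k)\times E_2(k))\otimes\QQ.\]
\end{thm}

\begin{rmk}
The curves $y^2=x(x-2)(x-5)$ and $y^2=x(x-7)(x-33)$ are admissible over $\QQ$. So are more than two thirds of all pairs with integer $a_i,b_i$ (Section~\ref{examples}). We do not prove that $T(X)$ is finite, and we prove nothing over fields with a complex place.
\end{rmk}

The proof occupies Sections~\ref{pencil}--\ref{symbols}. Two corollaries are deduced at the end of Section~\ref{symbols}.

\begin{cor}\label{cor1}
An admissible pair is clean, and the Kummer K3 surface of $(E_1\times E_2)_k$ has $\CH_0\otimes\QQ=\QQ$. If $k=\QQ$ and both curves have analytic rank at most $1$, then $X=E_1\times E_2$ satisfies
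\[\operatorname{rank}\CH_0(X)_0=\operatorname{ord}_{s=2}L(H^3(X),s).\]
\end{cor}

\begin{cor}\label{cor2}
If $E_1,\dots,E_n$ are pairwise admissible over $k$, then the Albanese kernel of $(E_1\times\dots\times E_n)_k$ is torsion.
\end{cor}

\section{Context}\label{context}

Mumford~\cite{mumford} showed that the Albanese kernel of a complex surface with $p_g>0$ is enormous. Any proof of the conjecture for such a surface must therefore use arithmetic. To our knowledge, no surface with $p_g>0$ over a number field was previously known to have torsion Albanese kernel.

Earlier work on $E_1\times E_2$ treats particular symbols. Prasanna and Srinivas used Heegner points to show that two pairs of rank $1$ curves are clean (see~\cite[\S2]{love}). Love~\cite{love} obtained a family of clean pairs from rational curves in the Kummer surface. Gazaki and Love~\cite{GL1,GL2} found examples of higher rank, and many relations coming from hyperelliptic curves.

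We use curves of genus $1$ in the Kummer surface. Such a curve does not kill a symbol, but it lets us trade the symbol for others. The argument has three parts.
\begin{enumerate}
\item It suffices to treat points over totally real fields $F$. Twice such a point moves in a pencil, whose members give points on twists $E_1^d,E_2^d$ over quadratic extensions $F'/F$. We find a member for which both $2$-Selmer groups are as small as possible (Sections~\ref{pencil} and~\ref{specialization}). This follows Swinnerton-Dyer's method~\cite{CSS}, with the theorem of Kai~\cite{kai} used as in~\cite{KP,zywina}.
\item We prove a converse theorem which shows that both twists have analytic rank $1$ (Section~\ref{converse}). The new points are then combinations of Heegner points. The device of multiplying a form of weight $3/2$ by a theta series and reducing modulo $2$ is due to Ono and Skinner~\cite{OS}. Much stronger $2$-converse theorems over $\QQ$, which use related ideas, have been announced in~\cite{openai}; see also~\cite{BT}. We need arbitrary totally real fields and do not use those results.
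\item We show that the relevant symbols of Heegner points vanish. They are Fourier coefficients of a Siegel modular form that must be zero (Section~\ref{symbols}).
\end{enumerate}

\subsection{Descent}
We write $F^\times/2$ for $F^\times/F^{\times2}$ and $G_F$ for the absolute Galois group. Quadratic characters $\chi_d$, residue symbols and Hilbert symbols take values in $\FF_2$. A finite set $S$ of places of a totally real field is \emph{large} if it contains the real and $2$-adic places and $\cO_S$ is a principal ideal domain. In that case $\cO_S^\times/2$ injects into $V_S=\bigoplus_{v\in S}F_v^\times/2$, and it is its own annihilator under the sum $\langle\ ,\ \rangle$ of the Hilbert symbols.

Let $E$ be $y^2=x(x-\alpha)(x-\beta)$ and let $N=E[2]$. Then
\[H^1(F,N)=\Hom(G_F,N)=N\otimes F^\times/2\]
is the group of triples of square classes with trivial product. On the twist $E^d:dy^2=x(x-\alpha)(x-\beta)$, a point with $y\ne0$ has Kummer class $(dx,d(x-\alpha),d(x-\beta))$. If $\sigma\in G_F$ acts on $E[4]$ as $1+2c(\sigma)$, with $c(\sigma)\in\End N$, then the Kummer class of $n\in E^d[2]$ is
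\begin{equation}\label{torsionclass}
\sigma\mapsto \chi_d(\sigma)n+c(\sigma)n.
\end{equation}
The local Kummer image $L_v(E^d)$ is its own annihilator under the tensor product of the Weil pairing and the Hilbert symbol. Suppose that $v$ is odd and $E$ has good reduction at $v$. If $v(d)$ is even, $L_v(E^d)$ is the unramified subgroup. If $v(d)$ is odd, it consists of the classes~\eqref{torsionclass} and is complementary to the unramified subgroup. In the second case we call $v$ a \emph{twisted place} of $E^d$. We write $\Sel$ for the $2$-Selmer group.

\subsection{Heegner points}\label{heegner}
An elliptic curve over $\QQ$ is modular over every totally real field~\cite{dieulefait}, and hence so are its quadratic twists.

Let $E$ be a modular elliptic curve over a totally real field $F\neq\QQ$. Let $K=F(\sqrt{-\xi})$ with $\xi$ totally positive, and let $\chi$ be a character of $\bA_{K,f}^\times/K^\times\bA_{F,f}^\times$. By the theorem of Tunnell and Saito, at each place exactly one quaternion algebra has the property that the representation attached to $E$ admits a nonzero $\chi$-equivariant functional. Let $\Sigma$ be the set of places where it is the division algebra. This set contains the real places, and contains no finite place that splits in $K$ or at which $E$ has good reduction. The sign of $L(E/K,\chi,s)$ is $(-1)^{\#\Sigma}$.

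Suppose the sign is $-1$. Fix a real place, let $B$ be the quaternion algebra ramified at the other places of $\Sigma$, and put $G=B^\times/F^\times$. The Shimura curve of level $\cU\subset G(\bA_f)$ has complex points $G(F)\backslash(\CC\setminus\RR)\times G(\bA_f)/\cU$. We always take $\cU$ neat. The morphisms from these curves to $E$ that kill the Hodge class on each component form, after tensoring with $\QQ$, an irreducible self-dual representation $\pi$ of $G(\bA_f)$.

An element $x\in B$ with $x^2=-\xi$ embeds $K$ in $B$. Let $z_x$ be its fixed point with eigenvalue $i\sqrt\xi$. The group $G_K$ acts on the points $[z_x,g]$ through left multiplication by $\bA_{K,f}^\times$, and complex conjugation sends $[z_x,g]$ to $[z_{-x},g]$. For $f\in\pi$ put
\[P_\chi(f)=\int_{\bA_{K,f}^\times/K^\times\bA_{F,f}^\times} f[z_x,t]\,\chi(t)\,dt\in E(\overline F)\otimes\CC.\]
The Gross--Zagier formula~\cite[Chapter 1]{YZZbook} gives
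\begin{equation}\label{GZ}
L'(E/K,\chi,1)\neq0\iff P_\chi(f)\ne0\text{ for some }f\in\pi.
\end{equation}

We also use two nonvanishing results. Prescribe the local classes of $d$ at a finite set of places containing the real places and the bad places of $E$; this fixes the sign of $E^d$. Then some such $d$ has $L(E^d,1)\neq0$ if the sign is $+1$, or $L'(E^d,1)\ne0$ if it is $-1$~\cite[Theorem B]{FH}. If $j(E)$ is not integral and $L(E,1)\ne0$, then $E(F)$ is finite~\cite{nekovar,YZZbook}.

\section{A Pencil of Quartic Curves in the Kummer Surface}\label{pencil}

Fix an admissible pair and put $X=E_1\times E_2$ and $\overline T=T(X_{\overline k})\otimes\QQ$. The symbols span $\overline T$, and $T(X_k)\otimes\QQ=\overline T^{G_k}$. We may therefore enlarge $k$. After adjoining $\sqrt{a_1b_1a_2b_2}$, we assume for the proof of Theorem~\ref{main} that
\begin{equation}\label{hyp}
\parbox{0.8\textwidth}{$a_1b_1a_2b_2$ is a square, and this is the only relation modulo squares among the six numbers of Definition~\ref{def:adm}.}
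\end{equation}

For $r\ne0$ such that $(r_1,r_2,r_3,r_4)=(a_1/r^2,\,b_1/r^2,\,a_2,\,b_2)$ has distinct entries, let $Y_r$ be the smooth projective curve
\[w^2=(x-r_1)(x-r_2)(x-r_3)(x-r_4).\]
It has rational points $W_i=(r_i,0)$, rational points $p_1,p_2$ above $x=0$, and rational points $p_3,p_4$ above $x=\infty$. We use the functions
\[\delta=x(x-r_3)(x-r_4),\qquad g=x-r_3,\qquad h_{ii'}=\frac{x-r_i}{x-r_{i'}}.\]
Modulo $2$ we have $\dv\delta\equiv p_1+p_2+p_3+p_4$ and $\dv g\equiv p_3+p_4$, while $\dv h_{ii'}=2(W_i-W_{i'})$. The formulas
\[P=(r^2x,\ r^3xw/\sqrt\delta),\qquad Q=(x,\sqrt\delta)\]
define a map $Y_r\to X/\pm1$. The images are fibers of the elliptic fibration $x_1/x_2$ of the Kummer surface~\cite{KS}. For a point $y$ of $Y_r$ put $z(y)=\{P,Q\}\in\overline T$. Since $z$ factors through $\CH_0(X_{\overline k}/\pm1)\otimes\QQ$,
\begin{equation}\label{move}
y_1+y_2\sim2y\ \text{ on }Y_r\quad\Longrightarrow\quad z(y_1)+z(y_2)=2z(y).
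\end{equation}

Let $(\alpha,\beta)$ be $(r_1,r_2)$ for $i=1$ and $(r_3,r_4)$ for $i=2$. Then $E_i$ has the model with roots $0,\alpha,\beta$, and $\delta\equiv x(x-\alpha)(x-\beta)$ modulo squares. So $y$ gives a point with abscissa $x$ on $E_i^{\delta(y)}$. Its sum with $(0,0)$ has Kummer class
\begin{equation}\label{sy}
s(y)=\bigl((1-x/\alpha)(1-x/\beta),\ 1-x/\alpha,\ 1-x/\beta\bigr).
\end{equation}

Let $Z^\circ$ be the surface of pairs $(r,y)$ with $y\in Y_r$ and $2y\not\sim p_m+p_{m'}$ for all $m,m'$, equal or not. This excludes $y=p_m$ and $y=W_i$. Let $Z$ be a smooth compactification of $Z^\circ$ that maps to $X/\pm1$. The map is surjective, so $z$ induces a surjection
\begin{equation}\label{surj}
\CH_0(Z)\otimes\QQ\to T(X_k)\otimes\QQ.
\end{equation}
The next lemma, a variant of a theorem of Moret-Bailly~\cite{MB}, provides convenient generators.

\begin{lem}\label{moving}
Let $Z$ be any smooth projective geometrically connected variety of positive dimension over $k$. Let $S_0$ be a finite set of places, with a nonempty open set $\Omega_w\subset Z(k_w)$ for each $w\in S_0$. Then $\CH_0(Z)\otimes\QQ$ is spanned by closed points of even degree that split over each $k_w$ into points of $\Omega_w$.
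\end{lem}
\begin{proof}
Let $x$ be a closed point. By Bertini's theorem and weak approximation, there is a smooth geometrically connected curve $C\subset Z$ through $x$ that meets every $\Omega_w$. Let $D$ be a multiple of $x$ of even degree $n>2g(C)$, and let $D_w$ be a sum of $n$ distinct points of $C\cap\Omega_w$. The map $C^n\to\operatorname{Pic}^nC$ is smooth at $D_w$. So the classes of such sums cover $D_w+O_w$ for some open neighborhood $O_w$ of $0$ in the $k_w$-points of the Jacobian.

By compactness there is $m\ge1$ with $m(D-D_w)\in O_w$ for all $w$. Then $mD\sim(m-1)D_w+D_w'$ for another such sum $D_w'$. The fiber of $C^{mn}\to\operatorname{Pic}^{mn}C$ is smooth at this point and finite over $|mD|$. A small perturbation therefore gives a member of $|mD|$ consisting of distinct points of $\Omega_w$. This is an open condition on $|mD|(k_w)$. Hilbert irreducibility with weak approximation~\cite{ekedahl} gives an irreducible member over $k$ that satisfies it for every $w$.
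\end{proof}

Now let $F/k$ be a finite extension over which~\eqref{hyp} still holds, and let $y\in Z^\circ(F)$ lie on $Y=Y_r$. The pencil $|2y|$ defines a double cover $t:Y\to\PP^1$. It ramifies at the translates of $y$ by $2$-torsion, so its branch points $e_1,\dots,e_4$ are rational. Put $e_m'=t(p_m)$. These eight points are distinct by the definition of $Z^\circ$, and we choose $t$ so that they are finite. Then $F(Y)=F(t,\sqrt q)$, where $q$ is a constant times $\prod(t-e_j)$.

Let $\cG\subset F(t)^\times/2$ be the group of classes of polynomials $c\prod(t-e_j)^{\epsilon_j}$ of even degree whose values at all the $e'_m$ are squares. Define $\cG'$ by exchanging the $e_j$ and the $e'_m$.

\begin{lem}\label{generic}
We have $\cG=\langle q\rangle$ and $\cG'=\langle\Nm\delta,\Nm g\rangle$, with norms taken from $F(Y)$ to $F(t)$.
\end{lem}
\begin{proof}
The $p_m$ are rational, so $q\in\cG$. The norms of $\delta$ and $g$ take square values at the branch points, so they lie in $\cG'$. Their exponent vectors are $(1,1,1,1)$ and $(0,0,1,1)$.

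Differences of ramification points and differences of the $W_i$ both run through the $2$-torsion of the Jacobian. Matching them gives relations
\begin{equation}\label{hrel}
h_{ii'}\equiv c\,(t-e_j)/(t-e_{j'})\quad\text{in }F(Y)^\times/2,\qquad c\in F^\times,
\end{equation}
in which every pair $i\ne i'$ and every pair $j\ne j'$ occurs. Hence the cross-ratio of $(e_j,e_{j'};e_1',e_3')$ is $h_{ii'}(p_1)/h_{ii'}(p_3)=r_i/r_{i'}$ modulo squares. By~\eqref{hyp} it is not a square. So $\cG$ contains no class $c(t-e_j)(t-e_{j'})$, and $\cG'$ contains no class $c(t-e_1')(t-e_3')$.
\end{proof}

\section{Specialization}\label{specialization}

\begin{defn}
An elliptic curve $A/F$ with rational $2$-torsion has \emph{minimal descent} if $\dim\Sel(A)=3$ and some $s_*\in\Sel(A)$ is surjective as a map $G_F\to A[2]$, trivial at one twisted place $\fp_*$, and ramified at another twisted place $\fp_\dagger$.
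\end{defn}

\begin{prop}\label{special}
There are a finite set $S_0$ of places of $k$, containing the real places, and nonempty open sets $\Omega_w\subset Z^\circ(k_w)$ with the following property. Let $y$ be a closed point as in Lemma~\ref{moving}, with residue field $F$. Then~\eqref{hyp} holds over $F$. Moreover $|2y|$ contains a point $y'$ whose residue field is a totally real quadratic extension $F'=F(\sqrt{q_0})$, such that $d=\delta(y')$ satisfies:
\begin{enumerate}
\item[(a)] $\Nm d$ is totally negative.
\item[(b)] Exactly one place $v_1$ of $F$ at which $E_1$ or $E_2$ has bad reduction fails to split in $K=F(\sqrt{q_0\Nm d})$. It splits in $F'$, and each $E_i^d$ is a Tate curve at one of the two places above it.
\item[(c)] $E_1^d$ and $E_2^d$ have minimal descent over $F'$.
\end{enumerate}
\end{prop}

The proof uses two lemmas. The first finds one space of square classes that is complementary to the local conditions of both curves. The second realizes that space globally.

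Put $N_i=E_i[2]$ and let $c_i:G_k\to\End N_i$ be as in~\eqref{torsionclass}. A line in $N_i$ stable under $c_i$ corresponds to a rational cyclic subgroup of order $4$. There is none, because $a_ib_i$, $a_i(a_i-b_i)$ and $b_i(b_i-a_i)$ are not squares. At a complex conjugation $c_i$ is an idempotent of rank one, so $N_i$ is absolutely simple. Also $E_1[4]\not\cong E_2[4]$, because $k(E_i[4])=k(\sqrt{-1},\sqrt{a_i},\sqrt{b_i},\sqrt{b_i-a_i})$. Hence the values of $(c_1,c_2)$ generate the algebra
\[\mathcal A=\End N_1\times\End N_2.\]

\begin{lem}\label{linear}
Let $W$ be a finite $\FF_2$-space with surjections $N_i\otimes W\to Q_i$, where $Q_1$ and $Q_2$ have the same even dimension. There are distinct odd places $w$ of good reduction, outside any given finite set, uniformizers $d_w$, and a subspace $U\subset W\oplus\bigoplus_w k_w^\times/2$ such that
\[N_i\otimes U\to Q_i\oplus\bigoplus_w H^1(k_w,N_i)/L_w(E_i^{d_w})\]
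is an isomorphism for $i=1,2$.
\end{lem}
\begin{proof}
The right $\mathcal A$-module $M=\bigoplus_i\Hom(N_i,Q_i)$ is free and is generated by the image of $W$. We must find vectors that map to an $\mathcal A$-basis of the enlarged module.

Add a place $w$ at whose Frobenius $(c_1,c_2)$ takes the value $c$. By~\eqref{torsionclass}, $M$ becomes $M\oplus\mathcal A$, the unramified nonsquare $\varepsilon_w$ maps to $(0,1)$, and $d_w$ maps to $(0,c)$. Choose $x\in W$, put $x+\varepsilon_w$ in our basis, and divide by the free submodule it generates. The quotient is $M$ again, but the image of our vector space now also contains $xc$. Repeating this, we can make the image stable under every value $c$, and hence under $\mathcal A$. It is then all of $M$, so it contains a basis.
\end{proof}

We use the following form of Kai's theorem~\cite[\S13]{kai}. Let $S$ be a finite set of places of a totally real field, containing the real ones, and let $e_1,\dots,e_n\in\cO_S$ be distinct. There are $u,u'\in\cO_S$ such that the $u-e_iu'$ generate distinct prime ideals of $\cO_S$. One may require that $(u,u')$ approximate a given pair at each finite place of $S$, and that $u'>0$ and $u/u'$ approximate a given number at each real place.

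\begin{lem}\label{primes}
In the setting of Lemma~\ref{generic}, let $F$ be totally real. Let $S$ be a large set such that the $e_j,e_m'$ lie in $\cO_S$, and their differences and the leading coefficient of $q$ are units. For $v\in S$ let $t_v\in F_v$ be different from the eight points, with $q(t_v)$ a square. Suppose evaluation at $(t_v)$ embeds $\cG'$ in $V=V_S$, and let $U\subset V$ be orthogonal to $\cG'$.

Then there are $u,u'\in\cO_S$, with $t_0=u/u'$ arbitrarily close to the $t_v$, as follows. The elements $\ell_j=u-e_ju'$ and $\ell_m'=u-e_m'u'$ are squarefree, pairwise coprime nonunits. Let $\Lambda$ and $\Lambda'$ be the sets of primes of $\cO_S$ dividing $\prod\ell_j$ and $\prod\ell_m'$, and put
\begin{align*}
\cH&=\{a\in\cO_{S\cup\Lambda}^\times/2: a\text{ is a square at each prime of }\Lambda'\},\\
\cH'&=\{b\in\cO_{S\cup\Lambda'}^\times/2: b\text{ is a square at each prime of }\Lambda\}.
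\end{align*}
Then $\cH\to V$ has image $U$ and kernel $\langle q(t_0)\rangle$, and $\cH'$ injects into $U^\perp$.
\end{lem}
\begin{proof}
We will choose finite sets $\Lambda_0,\Lambda_0'$ of auxiliary primes. Each auxiliary prime $\lambda$ is assigned one of the eight forms, some $\ell_j$ if $\lambda\in\Lambda_0$ and some $\ell'_m$ if $\lambda\in\Lambda_0'$, and a value $s_\lambda\in\FF_2$. We require the form to have valuation $1$ at $\lambda$, and $u'$ to be a unit with residue symbol $s_\lambda$. We then apply Kai's theorem to $S\cup\Lambda_0\cup\Lambda_0'$, with $(u,u')$ close to $(t_v,1)$ at the finite places of $S$. Each form is the product of its auxiliary primes and one more prime. So $(a,\epsilon)\mapsto a\prod\ell_j^{\epsilon_j}$ identifies
\[J=\cO^\times_{S\cup\Lambda_0}/2\oplus\FF_2^4\]
with $\cO_{S\cup\Lambda}^\times/2$. Let $J^+$ be the subspace where $|\epsilon|=\sum\epsilon_j$ vanishes.

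Let $\phi_m:J\to\FF_2$ be the sum of the residue symbols at the primes dividing $\ell_m'$. Then $\cH$ is the common kernel of the $\phi_m$ and the residue symbols at $\Lambda_0'$. Put $\tau_m=(t_v-e_m')_v\in V$. For $\lambda\in\Lambda_0$, assigned to $\ell_j$, fix a generator $\pi_\lambda$. Hilbert reciprocity and the congruence $\ell_j\equiv(e_m'-e_j)u'\pmod{\ell'_m}$ give
\begin{align*}
\phi_m(c)&=\langle c,\tau_m\rangle&&(c\in\cO_S^\times),\\
\phi_m(\pi_\lambda)&=s_\lambda+\langle\pi_\lambda,(e_j-e_m')\tau_m\rangle,\\
\phi_m(a,\epsilon)&=\phi_m\Bigl(a\prod_j(e_m'-e_j)^{\epsilon_j}\Bigr)&&((a,\epsilon)\in J^+).
\end{align*}
Thus $\phi_m|_{J^+}$ is determined before $\Lambda_0'$, $u$ and $u'$ are chosen.

\emph{Choice of $\Lambda_0$.} The index $j$, the value $s_\lambda$ and the class of $\pi_\lambda$ in $V$ can be chosen freely. Let $R\subset V\oplus\FF_2^4$ be the span of all possible vectors $(\pi_\lambda,(\phi_m(\pi_\lambda))_m)$. A pair $(b,\epsilon)$ annihilates $R$ exactly when $|\epsilon|=0$ and
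\[b=\prod_m\bigl((e_j-e'_m)\tau_m\bigr)^{\epsilon_m}\quad\text{for every }j.\]
Since $\cO_S^\times/2$ injects into $V$, this says that $b$ is the image of an element of $\cG'$ with exponent vector $\epsilon$. Our hypotheses therefore imply that $R$ contains $U\oplus0$ and surjects onto $\FF_2^4$. Choose $\Lambda_0$ so that its vectors span $R$. Then the $\phi_m$ are independent on $J^+$. Also the span of the $\pi_\lambda$ has a subspace $\widetilde U$ that is killed by the $\phi_m$ and maps isomorphically to $U$.

\emph{Choice of $\Lambda_0'$.} The residue symbol at an auxiliary prime $\lambda$ assigned to $\ell_m'$ is
\[(a,\epsilon)\mapsto\theta\Bigl(a\prod_j(e_m'-e_j)^{\epsilon_j}\Bigr)+s_\lambda|\epsilon|.\]
By Chebotarev's theorem $\theta$ can be any character of $\cO_{S\cup\Lambda_0}^\times/2$. The common kernel of all such functionals with $\theta(\widetilde U)=0$ is $\widetilde U\oplus\cG=\widetilde U\oplus\langle q\rangle$. First choose a prime giving the functional $|\epsilon|$. Then add primes with $\theta(\widetilde U)=0$ one at a time, each nonzero on the common kernel of the $\phi_m$ and the earlier functionals. Stop when this kernel lies in $\widetilde U\oplus\langle q\rangle$.

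The element $q(t_0)$ is a square at every prime of $\Lambda'$ and every place of $S$. So $\cH=\widetilde U\oplus\langle q(t_0)\rangle$, which proves the first assertion. Reciprocity shows that the image of $\cH'$ is orthogonal to $U$. By construction the residue symbols at $\Lambda'$ are independent on $J$. If $b\in\cH'$ is trivial in $V$, reciprocity with $J$ therefore shows that $b$ has even valuation on $\Lambda'$. Then $b\in\cO_S^\times/2$, and so $b=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{special}]
\emph{Step 1: local fibers.} Over a completion of $k$, let $y\in Z^\circ$, and let $y_1\ne y_2$ be rational points of the same curve, other than the $p_m$ and $W_i$, with $y_1+y_2\sim2y$. To this \emph{local fiber} attach
\[L_i^-=L(E_i^{\delta(y_1)})\cap L(E_i^{\delta(y_2)}),\qquad L_i^+=L(E_i^{\delta(y_1)})+L(E_i^{\delta(y_2)})=(L_i^-)^\perp,\]
and the square classes $n_\delta=\delta(y_1)\delta(y_2)$ and $n_g=g(y_1)g(y_2)$. By Weil reciprocity, $h_{ii'}(y_1)h_{ii'}(y_2)$ is a square. Adding the classes~\eqref{torsionclass} for the two twists, and then the classes~\eqref{sy}, gives
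\begin{equation}\label{forced}
N_i\otimes n_\delta\subset L_i^+,\qquad(1,n_g,n_g)\in L_i^+.
\end{equation}
We use four kinds of fiber. Note that $\delta$ takes every square class near each $p_m$.

\emph{Ordinary fibers.} For any $y$, take $y_1,y_2$ close to $y$. Then $n_\delta=n_g=1$ and $L_i^\pm=L(E_i^{\delta(y)})$.

\emph{Real fibers.} For any $y$, take $y_1$ close to $p_1$, on the side that makes $n_\delta<0$. The Kummer images of the two real twists are distinct lines, so $L_i^-=0$.

\emph{A special fiber at $w_1$.} Let $w_1$ be a place where both $j$-invariants are nonintegral. Choose square classes $d_1\ne d_2$ such that each $E_i$ becomes a Tate curve after twisting by one of them. Take general points $y_1,y_2$ close to $p_1$ with $\delta$-classes $d_1,d_2$, and let $y$ be their nearby midpoint. For the Tate curve $A$, the intersection of the two Kummer images is the image of the norms from $k_{w_1}(\sqrt{d_1d_2})$~\cite[Proposition 7]{kramer}. The Tate parameter is a square, so the norms have index $2$ in $A(k_{w_1})$. Hence $\dim L_i^-=\dim(k_{w_1}^\times/2)-1$.

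\emph{A special fiber at $w_2$.} Let $w_2$ be an odd place, prime to the six numbers, whose Frobenius on $k(E_1[4],E_2[4])$ is a complex conjugation. All the $r_i$ are squares in $k_{w_2}$. So the Kummer coordinates $h_{ii'}(p_1)/h_{ii'}(p_4)$ of $p_1-p_4$ are squares, and $p_1-p_4$ is divisible by $2$. Since $p_3+p_4\sim2W_1$, the class of $p_1+p_3$ is twice a rational point. We can therefore take general $y_1$ close to $p_1$ and $y_2$ close to $p_3$, with equal $\delta$-classes of odd valuation, and find $y$ with $2y\sim y_1+y_2$. Then $n_\delta=1$ and $n_g$ has odd valuation. Since $c_i(\Fr_{w_2})$ is not a scalar,~\eqref{torsionclass} gives
\begin{equation}\label{cut}
N_i\otimes n_g\not\subset L_i^+.
\end{equation}

\emph{Step 2: the set $S_0$.} Let $S_1$ be a finite set of finite places containing $w_1,w_2$, the $2$-adic and bad places, and places whose Frobenius elements generate $\Gal(k(E_1[4],E_2[4])/k)$. For $w\in S_1$ choose $\Omega_w$ so small that the square class of $\delta$ is constant on it. At $w_1$ and $w_2$ take a neighborhood of the point $y$ above, so small that each of its points has a special fiber with the same square classes.

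A \emph{packet} consists of two copies of each place of $S_1$, each with a local fiber. In the ordinary packet all the fibers are ordinary. In the special packet, one copy of $w_1$ and one copy of $w_2$ carry the special fibers. Let $V_0$ be the sum of the groups $k_w^\times/2$ over a packet; its dimension is even. We sum the spaces $L_i^\pm$ over the packet in the same way.

For the ordinary packet, apply Lemma~\ref{linear} with $W=V_0$ and $Q_i=(N_i\otimes V_0)/L_i^-$. For the special packet, $n_\delta$ and $n_g$ span a plane $\Pi\subset V_0$. By~\eqref{forced} and~\eqref{cut}, $(N_i\otimes\Pi)\cap L_i^+$ has dimension $3$. So the image $Q_i$ of $N_i\otimes\Pi^\perp$ in $(N_i\otimes V_0)/L_i^-$ has codimension $3$, and its dimension is $\dim V_0+1-3$. Apply Lemma~\ref{linear} again, with $W=\Pi^\perp$ and with new places.

Let $S_0$ consist of the real places, $S_1$, and the places from these two applications. At the latter choose $\Omega_w$ so that $\delta$ has class $d_w$. At real places put $\Omega_w=Z^\circ(\RR)$.

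\emph{Step 3: the space $U$.} Let $y$ and $F$ be as in the statement. All places of $S_0$ split completely in $F$, so $F$ is totally real and~\eqref{hyp} persists. Let $S$ be a large set of places of $F$ containing those above $S_0$ and satisfying the integrality conditions of Lemma~\ref{primes}. Enlarge it so that $Y$, the cover $t$, the divisors of our functions, and the relations~\eqref{hrel} spread out over $\cO_S$.

Since $[F:k]$ is even, the places above $S_1$ can be grouped into packets. Make one packet special and the rest ordinary, and let $v_1$ be the place with the special fiber at $w_1$. Give each packet its own places above those required by Lemma~\ref{linear}. Use real fibers at real places and ordinary fibers everywhere else. This defines $t_v$ for $v\in S$ and subspaces $L_i^\pm\subset N_i\otimes V$. The evaluation of $\cG'$ at the finite places is injective, with image $\Pi$.

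Each finite place $v\in S$ not yet used is odd and of good reduction. There we choose a line $U_v\subset F_v^\times/2$ with $N_i\otimes U_v$ complementary to $L_v(E_i^{\delta(y)})$ for both $i$. The unramified line works if $v(\delta(y))$ is odd, and a ramified line works otherwise. Let $U_f$ be the sum of these lines and the spaces from Lemma~\ref{linear}. Then $U_f\subset\cG'^\perp$.

Since $\cG'$ injects into the finite part of $V$, the space $\cG'^\perp$ surjects onto the real part. Let $U$ be the sum of $U_f$ and a lift of the real part to $\cG'^\perp$. As $L_i^-$ vanishes at real places, it meets $N_i\otimes U$ trivially and their sum has codimension $3$. That is,
\begin{equation}\label{transverse}
(N_i\otimes U)\cap L_i^-=0,\qquad\dim\bigl((N_i\otimes U^\perp)\cap L_i^+\bigr)=3.
\end{equation}

\emph{Step 4: the descent.} Apply Lemma~\ref{primes}. Put $q_0=q(t_0)$, and let $y'$ be the point above $t_0$. Every place of $S$ splits in $F'$, and (a) and (b) hold by the choice of fibers. Outside $S$, the extension $F'/F$ ramifies exactly at $\Lambda$. A prime dividing $\ell_m'$ splits, and $y'$ meets $p_m$ transversally at exactly one place above it. These are the only places outside $S$ where $d$ has odd valuation.

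Let $s\in\Sel(E_i^d/F')$. It is unramified above $\Lambda$, and the norm of a unit from an odd ramified quadratic extension is a square. So $\Nm s$ lies in $N_i\otimes\cH'$, and its image in $N_i\otimes V$ lies in $L_i^+$. By~\eqref{transverse}, these norms span a space of dimension at most $3$.

If $\Nm s$ is trivial, then by Hilbert's Theorem 90, $s$ comes from some $\gamma\in N_i\otimes F^\times/2$. At a prime of $\Lambda'$, the class $\gamma$ satisfies both the unramified and the twisted local condition, so it is trivial. Thus $\gamma\in N_i\otimes\cH$, and its image lies in $L_i^-$. By~\eqref{transverse}, $\gamma\in N_i\otimes q_0$, so $s=0$. Hence $\dim\Sel(E_i^d/F')\le3$.

Finally take $s_*=s(y')$. It is trivial at a twisted place where $y'$ meets $p_1$. Its last two coordinates have odd valuation at a twisted place where $y'$ meets $p_3$. By~\eqref{hrel}, its first coordinate is $c\,\ell_j\ell_{j'}$ with $c\in\cO_S^\times$. This is not in $\langle q_0\rangle\subset F^\times/2$, so it is not a square in $F'$. All three coordinates are nontrivial, which means that $s_*$ is surjective. Being nonzero and trivial at a twisted place, $s_*$ is independent of the torsion classes. This proves (c).
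\end{proof}

\section{A Converse Theorem}\label{converse}

\begin{thm}\label{conv}
Let $A$ be a modular elliptic curve over a totally real field $F\ne\QQ$, with nonintegral $j$-invariant and root number $-1$. If $A$ has minimal descent, then $L'(A,1)\ne0$.
\end{thm}

We place $A$ in a family of twists and look at the Heegner points in the family that are least divisible by $2$. We will show that the point on $A$ is one of them.

\subsection{Heegner points on twists}
The sign of a twist can be changed at a place where $j(A)$ is not integral. By~\cite{FH} there is therefore a totally positive $\xi_*$ such that $E=A^{-\xi_*}$ has $L(E,1)\ne0$. We may require $\xi_*$ to have odd valuation at $\fp_*$ and at some odd place $\fr$ where $A$ has good reduction. Then $E(F)$ is finite and $E$ has good reduction at $\fp_*$.

Choose a large set $S\not\ni\fp_*$ that contains the places ramified over $\QQ$ and all other bad places of $A$ and $E$. We may assume that $\xi_*\cO_S=\fp_*$ and, after enlarging $S$, that some $S$-unit is a nonsquare at $\fp_*$.

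Let $\cI$ be the set of ideals $\fa\subset\cO_S$ having a generator $\xi$ with $\xi/\xi_*$ a square at every place of $S$. Such a $\xi$ is unique up to the square of a unit. These are the ideals with the same Artin symbol as $\fp_*$ in $F(\sqrt{\cO_S^\times})$, so none of them is a square. Put $K_\fa=F(\sqrt{-\xi})$ and $A_\fa=E^{-\xi}$. The curve $A_\fa$ is isomorphic to $A$ at the places of $S$. It is twisted at the primes dividing $\fa$ to odd order and good elsewhere. With $N=A[2]$, minimal descent gives
\begin{equation}\label{star}
\{s\in N\otimes\cO_S^\times/2:\ s_v\in L_v(A)\text{ for }v\in S,\ \ s(\Fr_{\fp_*})=0\}=\{0,s_*\}.
\end{equation}

For the trivial character, all the fields $K_\fa$ give the same algebra $B$ in \S\ref{heegner}. Take $\cU$ maximal outside $S$, and a morphism $f\in\pi$ of level $\cU$. For finite $v\in S$, let $\phi_v$ be a compactly supported $\cU_v$-invariant integer-valued function on the elements of $B_v$ of trace $0$ and norm $\xi_*$. For $v\notin S$, let $\phi_v$ be the characteristic function of $M_2(\cO_v)$. Put $\phi=\prod\phi_v$. For $\fa\in\cI$ choose $x\in B$ with $x^2=-\xi$, and an idele $t$ with $\xi t_v^2=\xi_*$ on $S$ and $t_v=1$ elsewhere. Define
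\[y(\fa)=\sum_{g\in K_\fa^\times\backslash G(\bA_f)/\cU}\phi(t\,g^{-1}xg)\,f[z_x,g]\in E(K_\fa).\]

We can choose the data so that some $y(\fa)$ has infinite order. Indeed, by~\cite{FH} and~\eqref{GZ}, there is $\fa\in\cI$ for which $P_1$ is nonzero on a translate of some such $f$ by an element of $G(\bA_f)$ supported outside $S$. On $S$, let $\phi_v$ be the characteristic function of the orbit of $t_vx$. For $v\notin S$, a $GL_2(\cO_v)$-conjugacy class of matrices with trace $0$ and given nonzero determinant is determined by the ideal its entries generate. So a nonzero multiple of the period is an integer combination of points $y(\fa\fb^2)$, with $\fb$ fractional and $\fa\fb^2$ integral.

Splitting $2\phi_v$ into even and odd parts, we may also assume that each $\phi_v$ is even or odd. Then $y(\fa)$ is well defined up to sign. If $\phi$ were even, every $y(\fa)$ would lie in the finite group $E(F)$. So $\phi$ is odd and $y(\fa)\in A_\fa(F)$.

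Let $\nu$ be the largest integer such that for all $\fa\in\cI$ we can write
\[y(\fa)=2^\nu y_0(\fa)+\text{torsion},\qquad y_0(\fa)\in A_\fa(F).\]
Let $u(\fa)\in\Sel(A_\fa)$ be the Kummer class of $y_0(\fa)$. A curve with a twisted place has no rational point of order $4$, so $u(\fa)$ is well defined modulo the classes~\eqref{torsionclass}. By maximality, some $u(\fa)$ is nonzero modulo those classes.

\subsection{Reduction at an inert prime}
Call a prime $\fq\notin S$ \emph{adapted} to $\fa\in\cI$ if it is prime to $\fa$, inert in $K_\fa$, and $A_\fa[2^{\nu+2}]$ is rational over $F_\fq$. Let $\cI_\fq$ be the set of ideals to which $\fq$ is adapted. If this set is nonempty, the third condition follows from the first two. Fix a linear form $\psi:N\to\FF_2$. The torsion classes vanish at $\fq$, so we can define
\[b(\fa)=\psi\bigl(u(\fa)(\Fr_\fq)\bigr),\qquad\fa\in\cI_\fq.\]

\begin{lem}\label{frobenian}
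There is a finite set $S'\supset S\cup\{\fq\}$, avoiding any given finite set of other primes, with the following property. Let $\Gamma$ be the Galois group of the maximal extension of $F$ unramified outside $S'$, and let $\Gamma^2$ be the closed subgroup generated by squares. Let $C\in\Gamma/\Gamma^2$ be the Artin symbol of a member of $\cI_\fq$ prime to $S'$, so that every ideal prime to $S'$ with symbol $C$ lies in $\cI_\fq$. Then there is a locally constant class function $\Phi:C\to\FF_2$ such that:
\begin{enumerate}
\item[(i)] $b(\fp)=\Phi(\Fr_\fp)$ if $\Fr_\fp\in C$;
\item[(ii)] $b(\fp\fp')=\Phi(\sigma\tau)+\Phi(\sigma\tau^{-1})$ if $\fp\neq\fp'$ have Frobenius elements $\sigma,\tau$ with $\sigma\tau\in C$;
\item[(iii)] if $\Phi=0$, then $b(\fa)=0$ for every $\fa$ with symbol $C$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{A theta series.} The curves $A_\fa$ with $\fa\in\cI_\fq$ have a common group of $\FF_\fq$-points $\overline A\subset E(\overline\FF_\fq)$. The Kummer map identifies $\overline A/2$ with $N$. Since $\overline A$ contains $E[2^{\nu+2}]$, there is a homomorphism $\Psi:E(\overline\FF_\fq)\to\QQ/2\ZZ$ with $\Psi(2^\nu a)=\psi(a)\in\ZZ/2\ZZ$ for $a\in\overline A$. Rational torsion reduces into $2^{\nu+1}\overline A$. Hence $\Psi$ sends the reduction of $y(\fa)$ to $b(\fa)$.

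Let $B'$ be the totally definite quaternion algebra that is ramified at $\fq$ and agrees with $B$ at the other finite places. Let $G'=B'^\times/F^\times$. Replace $\cU_\fq$ by the image of the units of the maximal order to get $\cU'\subset G'(\bA_f)$. The Shimura curve has good reduction at $\fq$. Its supersingular points are $G'(F)\backslash G'(\bA_f)/\cU'$, compatibly with the Hecke action away from $\fq$, and CM points with $\fq$ inert reduce to them~\cite{carayol,CV}. Let $h$ be a $\QQ$-valued function on this set that lifts $\Psi\circ f$.

Suppose that $x$ is integral at $\fq$. In the tower of levels prime to $\fq$, the point $[z_x,1]$ is fixed by $K_\fa^\times$. So it reduces to a point $[g_0]$ with $g_0xg_0^{-1}\in B'$. Away from $\fq$, the reduction of $[z_x,g]$ is then $[g_0g]$. Since $B'^\times$ permutes the square roots of $-\xi$ transitively, the divisor defining $y(\fa)$ reduces to
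\begin{equation}\label{red}
\sum_{[g]}\Bigl(\sum_{x'}\phi^\fq(t\,g^{-1}x'g)\Bigr)[g].
\end{equation}
Here $\phi^\fq$ omits the factor at $\fq$. The inner sum is over those $x'\in B'$ with $x'^2=-\xi$ for which $g_\fq^{-1}x'g_\fq$ reduces to a fixed one of the two square roots of $-\xi$ in the residue field of $B'_\fq$. The other root gives the negative of~\eqref{red}.

For finite $v\in S$, extend $\phi_v$ to a Schwartz function on the trace zero elements by making it invariant under a small open group of scalars. Fix a unit $x_0\in B'_\fq$ of trace $0$. Let $\phi'_\fq$ be the characteristic function of its residue class, and put $\phi'=\phi^\fq\phi'_\fq$. For $\xi\in F$ and any finite idele $t$, set
\[c(\xi,t)=\sum_{[g]}h(g)\sum_{x'\in B',\ \tr x'=0,\ \nrd x'=\xi}\phi'(t\,g^{-1}x'g).\]
This vanishes unless $\xi$ is totally positive, $\xi t^2$ lies in fixed small neighborhoods of $\xi_*$ on $S$ and of $\nrd x_0$ at $\fq$, and $\fa=\xi t^2\cO_S$ is integral. In that case $\fa\in\cI_\fq$. Rescaling $x'$ by $F^\times$ and using~\eqref{red}, we see that $c(\xi,t)$ is an integer congruent to $b(\fa)$ modulo $2$. Since $\phi^\fq$ is odd, replacing $\phi'_\fq$ by its odd part does not change $c$.

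\emph{Passage to weight $2$.} The $c(\xi,t)$ are the coefficients of a ternary theta series. Multiply it by the unary theta series of $\cO_F$. The product is a holomorphic form of parallel weight $2$ on $SL_2(\bA)$, spherical outside $S\cup\{\fq\}$. Its $\xi$-th coefficient at $\operatorname{diag}(t,t^{-1})$ is $|t|^2c'(\xi,t)$, where
\[c'(\xi,t)=\sum_{a\in F\cap t^{-1}\widehat\cO_F}c(\xi-a^2,t)\equiv c(\xi,t)\pmod2.\]
Each local Schwartz function is even or odd, so the center of $SL_2(\bA)$ acts on this form by a character. Extend it to a Hecke character $\omega$ of $2$-power order that is trivial at infinity. By Chevalley's theorem on units~\cite{chevalley}, we can make $\omega$ unramified at the primes to be avoided. Let $S'$ be the union of $S\cup\{\fq\}$ and the ramified places of $\omega$.

Our form extends to a holomorphic form on $GL_2(\bA)$ with central character $\omega$, spherical outside $S'$ (compare~\cite{LL}). Explicitly, extend it to $GL_2(F)\bA^\times SL_2(\bA)$ using $\omega$. Make it right invariant under $\operatorname{diag}(a,1)$ for unit ideles $a$ close to $1$ on $S'$, and set it equal to zero elsewhere. This is consistent because an element of $F^\times$ with even valuations that is a square on $S$ is a square.

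Decompose the extension into eigenforms for the Hecke operators outside $S'$, with eigenvalues $\lambda_j(\fa)$. Each has a representation $\rho_j:\Gamma\to GL_2(\overline\QQ_2)$ with $\tr\rho_j(\Fr_\fp)=\lambda_j(\fp)$, by~\cite{taylor} in the cuspidal case. Here we identify $\CC$ with $\overline\QQ_2$. The $\rho_j$ have a common determinant $\eta$, the product of $\omega$ and the cyclotomic character. It is congruent to $1$ modulo the maximal ideal.

For every $\fa$ with symbol $C$, we can choose $(\xi,t)$ so that $\xi t^2$ generates $\fa$ and takes one fixed value at the finite places of $S'$, in the neighborhoods above. The Whittaker expansion then gives constants $w_j$ with
\[\omega(t)\,c'(\xi,t)=\sum_jw_j\lambda_j(\fa).\]
The left side is integral and reduces to $b(\fa)$. By Chebotarev's theorem, $\sum w_j\tr\rho_j$ is therefore integral on $C$, with reduction $\Phi$ valued in $\FF_2$. This proves (i). The identity
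\[\tr\rho_j(\sigma)\tr\rho_j(\tau)=\tr\rho_j(\sigma\tau)+\eta(\tau)\tr\rho_j(\sigma\tau^{-1})\]
proves (ii). Since $\fa$ is not a square, this identity and the Hecke recursions express $\lambda_j(\fa)$ as a combination of traces of elements of $C$. The coefficients are integral and independent of $j$, which proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{conv}}
For an odd prime $\fp$, let $\iota_\fp\in G_F$ lift a generator of tame inertia. It acts on the Tate module $T_2A_\fa$ by $-1$ if $\fp$ is twisted and by $1$ if $\fp$ is good. The element $\iota_\fr$ is nontrivial on every $K_\fa$, but is trivial on $T_2A_\fa$ and is killed by Selmer classes.

Suppose $\gamma\in G_F$ is trivial on $T_2A_\fa$ for one or two ideals $\fa$. Then $\gamma$ or $\gamma\iota_\fr$ is nontrivial on each corresponding $K_\fa$. By Chebotarev's theorem, there is a prime $\fq$ adapted to these ideals such that their Selmer classes take the same values at $\Fr_\fq$ as at $\gamma$.

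\emph{Step 1: some prime $\fp_1\ne\fp_*$ in $\cI$ has $u(\fp_1)=s_*$ modulo torsion classes.}
Take $\fa$ with $u(\fa)$ nonzero modulo torsion classes. Normalize $u(\fa)$ to be trivial at a prime $\fp$ dividing $\fa$ to odd order. If it is ramified at another such prime $\fp'$, put $\gamma=\iota_\fp\iota_{\fp'}$. Otherwise it is trivial at all these primes. It then vanishes on the Artin symbol of $\fa$, and equals $s_*$ by~\eqref{star}. In that case put $\gamma=\iota_\fp\iota_{\fp_\dagger}$.

In both cases $\gamma$ is trivial on $T_2A_\fa$ and $u(\fa)(\gamma)\ne0$. So we can choose $\fq$ and $\psi$ with $b(\fa)=1$. By parts (iii) and (i) of Lemma~\ref{frobenian}, infinitely many primes $\fp_1$ have $b(\fp_1)=1$. For each of them,~\eqref{star} forces $u(\fp_1)=s_*$.

Now choose $\fq$ again, using $\gamma=\iota_{\fp_\dagger}\iota_{\fp_1}\iota_{\fp_*}$. This element is trivial on $T_2A_{\fp_1}$ and $T_2A_{\fp_*}$, and $s_*(\gamma)\ne0$. We obtain $\fq$ adapted to both primes, and $\psi$, with
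\begin{equation}\label{detect}
b(\fp_1)=\psi(s_*(\Fr_\fq))=1.
\end{equation}
Let $S'$, $C$ and $\Phi$ be as in Lemma~\ref{frobenian}. Note that $s_*$ vanishes on $C$.

\emph{Step 2: if $\sigma\tau\in C$ and $s_*(\tau)\ne0$, then $\Phi(\sigma\tau)=\Phi(\sigma\tau^{-1})$.}
Suppose not, and put $n=s_*(\sigma)=s_*(\tau)$. Choose a prime $\fp=\pi\cO_S$ with Frobenius close to $\sigma$. Choose primes $\fp',\fp''$ with Frobenius close to $\tau$, at which $\pi$ has opposite residue symbols. This is possible because $F(\sqrt\pi)$ ramifies outside $S'$. By (ii),
\[b(\fp\fp')=b(\fp\fp'')=1.\]
Normalize $s'=u(\fp\fp')$ to be trivial at $\fp'$, and $s''=u(\fp\fp'')$ to be trivial at $\fp''$. Both classes lie in $N\otimes\cO_{S\cup\{\fp\}}^\times/2$.

If $s'$ were unramified at $\fp$, it would vanish at $\sigma$ and at $\tau$. By~\eqref{star} it would then be zero, which is false. Reciprocity between $s'$ and $s_*$ shows that $s'(\iota_\fp)$ is orthogonal to $n$ under the Weil pairing. Hence $s'(\iota_\fp)=n$, and likewise $s''(\iota_\fp)=n$.

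So $s=s'+s''$ lies in $N\otimes\cO_S^\times/2$ and satisfies the local conditions on $S$. Since $s''-n\otimes\pi$ takes equal values at $\Fr_{\fp'}$ and $\Fr_{\fp''}$, we have
\[s(\tau)=s''(\Fr_{\fp'})=n.\]
Let $\xi',\xi''$ be the chosen generators of $\fp\fp'$ and $\fp\fp''$. Their product is a square on $S$, so by reciprocity with $\pi$ it is the unramified nonsquare at $\fp$. By~\eqref{torsionclass}, the restriction of $s$ at $\fp$ is $n\otimes\xi'\xi''$. Thus $s(\sigma)=n$ as well.

It follows that $s\ne0$ and $s(\sigma\tau)=0$, so $s=s_*$ by~\eqref{star}. But $\psi(s(\Fr_\fq))=1+1=0$, contradicting~\eqref{detect}.

\emph{Step 3: conclusion.} Let $\Gamma_0\subset\Gamma$ be the kernel of $s_*$. Step 2 says that $\Phi(\gamma\tau^2)=\Phi(\gamma)$ for $\gamma\in C$ and $\tau\notin\Gamma_0$. Consider the quotient of $\Gamma$ by the closed normal subgroup generated by these $\tau^2$. There every element outside $\Gamma_0$ is an involution, and so acts on $\Gamma_0$ by inversion. Since $s_*$ is surjective, we can find $\tau,\tau'$ with $\tau,\tau',\tau\tau'$ all outside $\Gamma_0$. Then $\tau\tau'$ acts both trivially and by inversion, so the quotient has exponent $2$. The $\tau^2$ therefore generate $\Gamma^2$, and $\Phi$ is constant on $C$.

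Apply this with two sets $S',S''$ that avoid $\fp_1,\fp_*$ and meet in $S\cup\{\fq\}$. There is a prime element with the square classes of the generator of $\fp_1$ on $S'$, and those of $\xi_*$ on $S''$. Comparing with this prime gives $b(\fp_*)=b(\fp_1)=1$. So $y(\fp_*)$ has infinite order. It is a combination of periods $P_1$ of translates of $f$, so~\eqref{GZ} gives $L(E,1)L'(A,1)\ne0$.\qed

\section{Symbols of Heegner Points}\label{symbols}

We extend the symbol and the Galois action $\CC$-linearly. A bar denotes the Galois action of complex conjugation.

\begin{prop}\label{vanish}
In the setting of \S\ref{heegner}, let $E_1,E_2$ be nonisogenous modular elliptic curves over $F$. Suppose that $(E_1,\chi)$ and $(E_2,\chi)$ give the same set $\Sigma$, of odd cardinality. For all $f_i\in\pi_i$, the points $P=P_\chi(f_1)$ and $Q=P_{\chi^{-1}}(f_2)$ satisfy
\[\{P,Q\}+\{\overline P,\overline Q\}=0\quad\text{in }\overline T\otimes\CC.\]
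\end{prop}
\begin{proof}
It suffices to prove that for all $f_1,f_2$,
\begin{equation}\label{diag}
\sum_\pm\int\{f_1[z_{\pm x},t],f_2[z_{\pm x},t]\}\,dt=0.
\end{equation}
The proposition follows by translating $f_1$ by $t'\in\bA_{K,f}^\times$ and integrating against $\chi(t')$.

The quadratic space $(B,\nrd)$ has signature $(2,2)$ at one real place and $(4,0)$ at the others. Its GSpin group is the group of pairs $(g_1,g_2)$ in $B^\times\times B^\times$ with equal norms. Its Shimura surface is compact and maps to the square of our Shimura curve. Take a small level, maximal at almost all places, at which $f_1$ and $f_2$ are defined. Compose $\{f_1,f_2\}$ with an arbitrary linear form on $\overline T$. This gives a linear form $\mu$ on the zero-cycle classes of the surface.

Let $Z(\beta,\phi)$ be Kudla's special zero-cycle~\cite{kudla}, for a totally positive semidefinite symmetric $2\times2$ matrix $\beta$ and a Schwartz function $\phi$ on $B(\bA_f)^2$ of this level. Put
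\[\Theta_\phi(\tau)=\sum_\beta\mu(Z(\beta,\phi))\,e^{2\pi i\tr\beta\tau}.\]
The pair $(1,x)$ has Gram matrix $\beta=\operatorname{diag}(1,\xi)$, and its stabilizer is the diagonal $K^\times$. Choose $\phi$ to select the orbit of this pair under the level subgroup. The coefficient of $\beta$ is then a nonzero multiple of the value of our linear form on the left side of~\eqref{diag}. So we must show that $\Theta_\phi=0$ for all $\phi$.

\emph{The singular coefficients vanish.} If $\beta$ has rank $1$, then $Z(\beta,\phi)$ is a combination of Hodge classes of Hecke translates of the diagonal curve. Summing $\{f_1,f_2\}$ over the Hodge class, normalized to have degree $1$, is a $G(\bA_f)$-invariant bilinear map $\pi_1\times\pi_2\to\overline T$. It is zero because $\pi_1\not\cong\pi_2$. If $\beta=0$, the cycle is a combination of exterior products of Hodge classes, which the $f_i$ kill.

\emph{Modularity.} Yuan, Zhang and Zhang~\cite[Theorem 1.2 and its proof]{YZZ} show that if these series converge absolutely, then $\phi\mapsto\Theta_\phi$ is an $Sp_4(\bA_f)$-equivariant map from the Weil representation to holomorphic automorphic forms of parallel weight $2$. We prove convergence in Appendix~\ref{convergence}. The forms are cuspidal by the previous paragraph.

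\emph{Vanishing.} Suppose the map is nonzero, and project it nontrivially to an irreducible cuspidal representation $\Pi$ of $Sp_4(\bA)$. Let $\mathbb B_v$ be the quaternion algebra over $F_v$ that is a division algebra exactly when $v\in\Sigma$. For finite $v$, the representation $\Pi_v$ is a quotient of the Weil representation of $\mathbb B_v$. For real $v$, it is the irreducible module of lowest weight $(2,2)$, which is the theta lift of the trivial representation of the compact group $O(4)$. So $\Pi_v$ occurs in the theta correspondence with $\mathbb B_v$ at every place.

At almost all places, $\mu$ is a spherical Hecke eigenvector with the eigenvalues of $\pi_1\boxtimes\pi_2$. By the unramified theta correspondence~\cite{rallis}, the partial standard $L$-function of $\Pi$ is
\[L^S(s,\Pi)=\zeta_F^S(s)\,L^S(s,\pi_1\times\pi_2).\]
The second factor does not vanish at $s=1$~\cite{shahidi}, so the product has a pole there. By Kudla and Rallis~\cite[Theorem 7.2.5]{KR}, such a pole implies that $\Pi$ has a nonzero global theta lift to $O(V')$, for some quadratic space $V'$ over $F$ of dimension $4$ and trivial discriminant. After possibly replacing $V'$ by its negative, $\Pi_v$ occurs in the correspondence with $V'_v$ for every $v$.

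By the conservation relation~\cite{SZ}, the first occurrences of $\Pi_v$ in two different even-dimensional Witt towers of trivial discriminant have dimensions adding to at least $12$. Hence $V'_v\cong\mathbb B_v$ for every $v$. Since $\#\Sigma$ is odd, this contradicts the product formula for the Hasse invariants of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{surj} and Lemma~\ref{moving}, it suffices to show that $z(y)=0$ for each point $y$ as in Proposition~\ref{special}. Let $F,F',K,y',d$ be given by that proposition.

The curves $E_1$ and $E_2$ are not isogenous over $F$. Indeed,~\eqref{hyp} holds over $F$. A cyclic isogeny of odd degree would give $E_1[4]\cong E_2[4]$. One of even degree would give a rational cyclic subgroup of order $4$ in $E_1$, since both curves have rational $2$-torsion.

Let $H$ be the Galois closure of $F'(\sqrt d)$ over $F$. By (a), $\Gal(H/F)$ is dihedral of order $8$, the field $K$ is CM, and $H/K$ is cyclic. Let $\chi$ be a faithful character of $\Gal(H/K)$. The two-dimensional irreducible representation $\rho$ of $\Gal(H/F)$ is induced both from $\chi$ and from the quadratic character of $F'(\sqrt d)/F'$. Its determinant is the character of $K/F$, so $\chi$ is trivial on $\bA_F^\times$. We have
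\[L(E_i/K,\chi^{\pm1},s)=L(E_i^d/F',s).\]

We next compute $\Sigma$. By (b), it contains no finite place other than $v_1$. At $v_1$, the representation $\rho$ is the sum of the distinct quadratic characters $\mu_1,\mu_2$ given by the two local classes of $d$. So $\chi_{v_1}=\mu_1\circ\Nm=\mu_2\circ\Nm$. The curve $E_i$ is the twist of a Tate curve by some $\mu_m$. Its representation of the division algebra is therefore $\mu_m\circ\nrd$, which restricts to $\chi_{v_1}$. For both curves, then, $\Sigma$ consists of $v_1$ and the real places. Its cardinality is odd because $[F:\QQ]$ is even.

Thus both curves $E_i^d/F'$ have root number $-1$. By (c) and Theorem~\ref{conv}, they have analytic rank $1$. By~\eqref{GZ}, there are nonzero Heegner points $P=P_\chi(f_1)$ and $Q=P_{\chi^{-1}}(f_2)$.

By (c), each $E_i^d(F')$ has rank at most $1$. So the $\rho$-isotypic part $M_i$ of $E_i(H)\otimes\CC$ is a single copy of $\rho$. The invariants of $M_1\otimes M_2$ form a line, spanned by $P\otimes Q+\overline P\otimes\overline Q$. By Proposition~\ref{vanish}, the symbol vanishes on this line.

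The point $(P',Q')\in X(F'(\sqrt d))$ above $y'$ is negated by $\sqrt d\mapsto-\sqrt d$. Hence $P'\in M_1$ and $Q'\in M_2$. If $y''$ is the conjugate of $y'$ over $F$, then~\eqref{move} gives
\[0=\sum_{\sigma\in\Gal(H/F)}\{\sigma P',\sigma Q'\}=4z(y')+4z(y'')=8z(y).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The symbols of $k$-points generate a finitely generated torsion group, which is finite. The rational Chow group of zero-cycles of the Kummer surface is the part of $\CH_0(X)\otimes\QQ$ fixed by $-1$, and this is $\QQ$ by Theorem~\ref{main}. Finally $L(H^3(X),s)=L(E_1,s-1)L(E_2,s-1)$, so the rank formula follows from the theorem of Gross--Zagier and Kolyvagin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By Lemma~\ref{moving}, the rational Chow group is spanned by closed points whose residue field $F$ is totally real and linearly disjoint from $k(E_1[4],\dots,E_n[4])$. Every pair remains admissible over $F$. Expand such a point $(P_1,\dots,P_n)$ as the exterior product of the cycles $[0]+([P_i]-[0])$. Each term with two or more factors $[P_i]-[0]$ is torsion, by Theorem~\ref{main} over $F$. So modulo torsion every zero-cycle is supported on the coordinate axes. Such a cycle is trivial if its degree and its Albanese image are.
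\end{proof}

\section{Examples}\label{examples}

\subsection{An Explicit Pair}
The curve $y^2=x(x-a)(x-b)$ has
\[j=\frac{256(a^2-ab+b^2)^3}{a^2b^2(b-a)^2}.\]
For integers $a,b$, an odd prime that divides exactly one of $a,b,b-a$ therefore divides the denominator of $j$. Take $(a_1,b_1)=(2,5)$ and $(a_2,b_2)=(7,33)$. Condition (ii) holds at $3$, and the six numbers are $2,5,3,7,33,26$. This pair is admissible over every totally real field that meets $\QQ(\sqrt2,\sqrt3,\sqrt5,\sqrt7,\sqrt{11},\sqrt{13})$ only in $\QQ$. In particular it is admissible over every totally real field of odd degree.

\subsection{The Proportion of Admissible Pairs}
Order the integer quadruples $(a_1,b_1,a_2,b_2)$ with $0<a_i<b_i$ by their largest entry. Over $\QQ$, condition (i) fails only on a thin set, which has density $0$. An odd prime $p$ divides exactly one of $a,b,b-a$ with density $3(p-1)/p^2$. So the admissible pairs have lower density at least
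\[1-\prod_{p=3,5,7,11,13}\Bigl(1-\frac{9(p-1)^2}{p^4}\Bigr)>\frac23.\]
The same reasoning at the prime $3$ shows that Corollary~\ref{cor2} applies in every dimension.

Other pairs remain open. We used the rational $2$-torsion to make the branch points in Section~\ref{pencil} rational, and condition (ii) to put both elliptic curves on one Shimura curve.

\appendix
\section{Convergence for Proposition~\ref{vanish}}\label{convergence}

Over $\QQ$, convergence of such series is a theorem of Bruinier and Westerholt-Raum~\cite{BR}. We follow Pollack's method~\cite{pollack}. Put $n=[F:\QQ]$ and write $\N$ for the absolute norm.

Fix a finite-dimensional space of Schwartz functions of our level that is stable under $Sp_4(\widehat\cO_F)$, with its $L^2$-norm. For $\beta$ totally positive definite and a lattice $M=F^2\cap g\widehat\cO_F^2$, let $\alpha(\beta,M)$ be the norm of the functional
\[\phi\mapsto\mu\bigl(Z(\beta,\phi(\,\cdot\,g))\bigr).\]
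It depends only on the isometry class of the quadratic lattice $(M,\beta)$. It vanishes unless the values of $\beta$ on $M$ lie in a fixed fractional ideal, and we consider only such lattices. Let $\Delta$ be the norm of the discriminant. There are finitely many classes with $\Delta\le D$; let $\alpha(D)$ be the maximum of $\alpha$ on them. It suffices to show that $\alpha(D)$ grows polynomially.

Take $(M,\beta)$ with $\Delta$ large. By Minkowski's theorem we may assume that $M=\fa\oplus\fb$, with $\fa,\fb$ in a fixed set of ideal class representatives, and that $m=\beta_{11}$ has $1\ll\N m\ll\Delta^{1/2}$. After scaling by a unit, the conjugates of $m$ are comparable.

The Fourier--Jacobi coefficient of index $m$ is a sum of products of unary theta series with generating series of special divisors on Shimura curves. The latter are modular~\cite[Theorem 1.3]{YZZ}. Its theta decomposition is therefore a vector-valued form $h$ of weight $3/2$, for a unitary representation of the metaplectic cover of $SL_2(\cO_F)$. The form $h$ is cuspidal because the singular coefficients vanish.

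At the cusp given by an ideal class $\fb'$, write $h=\sum c_\nu e^{2\pi i\tr\nu\tau}$. Here $\nu$ is totally positive and $m\nu$ lies in a fixed fractional ideal. Up to a constant, the entries of $c_\nu$ are the $O(\N m)$ functionals attached to the lattices $(\fa\oplus\fb',\beta')$ with $\beta'_{11}=m$ and $\det\beta'=m\nu$. All implied constants are independent of $m$.

Let $H$ be the maximum of the invariant function $\N(y)^{3/4}\|h(\tau)\|$, where $y=\operatorname{Im}\tau$. Integrating over the real part of $\tau$ gives, for every $y$,
\begin{equation}\label{hecke}
\|c_\nu\|\,\N(y)^{3/4}e^{-2\pi\tr\nu y}\ll H.
\end{equation}
The maximum is attained in a Siegel domain at one of the cusps, where all coordinates of $y$ are bounded below. Applying~\eqref{hecke} at $y/2$, we see that the term of index $\nu$ contributes $O(He^{-c\tr\nu})$ there, for a fixed $c>0$. For $R\ge1$ there are $O(R^n\N m)$ indices with $\tr\nu\le R$. So if $R=C\log(2+\N m)$ with $C$ large enough, the terms with $\tr\nu>R$ contribute at most $H/2$.

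Each remaining term contributes $O(\|c_\nu\|\N(\nu)^{-3/4})$, and $\N\nu\gg1/\N m$. The lattices that occur in these terms have discriminant norm $O(R^n\N m)$, which is at most $\Delta^{2/3}$. Hence $H\ll\Delta^2\alpha(\Delta^{2/3})$.

Finally take $\nu=\det\beta/m$ and $y=1/\nu$ in~\eqref{hecke}. This gives $\alpha(\beta,M)\ll\Delta^{3/4}H$, and so
\[\alpha(D)\ll D^3\alpha(D^{2/3})\]
for large $D$. Iterating yields a polynomial bound, because $\sum_j(2/3)^j$ converges.

\begin{thebibliography}{99}
\bibitem{beilinson} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289, Springer, 1987.
\bibitem{bloch} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).
\bibitem{BR} J. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015); correction, arXiv:2510.05031.
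\bibitem{BT} A. Burungale and Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.
\bibitem{carayol} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem{chevalley} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).
\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov and P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. 134 (1998).
\bibitem{CV} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).
\bibitem{dieulefait} L. Dieulefait, \emph{Automorphy of $\mathrm{Symm}^5(GL(2))$ and base change}, J. Math. Pures Appl. 104 (2015).
\bibitem{ekedahl} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, Progr. Math. 91, Birkh\"auser, 1990.
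\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $GL(2)$}, Ann. of Math. 142 (1995).
\bibitem{GL1} E. Gazaki and J. Love, \emph{Torsion phenomena for zero-cycles on a product of curves over a number field}, arXiv:2204.05876.
\bibitem{GL2} E. Gazaki and J. Love, \emph{Hyperelliptic curves mapping to abelian varieties and applications to Beilinson's conjecture for zero-cycles}, arXiv:2309.06361.
\bibitem{kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.
\bibitem{KP} P. Koymans and C. Pagano, \emph{Elliptic curves of rank one over every number field}, preprint, 2025.
\bibitem{kramer} K. Kramer, \emph{Arithmetic of elliptic curves upon quadratic extension}, Trans. Amer. Math. Soc. 264 (1981).
\bibitem{kudla} S. Kudla, \emph{Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).
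\bibitem{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem{KS} M. Kuwata and T. Shioda, \emph{Elliptic parameters and defining equations for elliptic fibrations on a Kummer surface}, Adv. Stud. Pure Math. 50 (2008).
\bibitem{LL} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $SL(2)$}, Canad. J. Math. 31 (1979).
\bibitem{love} J. Love, \emph{Rational equivalences on products of elliptic curves in a family}, arXiv:2003.02494.
\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).
\bibitem{mumford} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).
\bibitem{nekovar} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. 320 (2007).
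\bibitem{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998).
\bibitem{openai} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves} and \emph{A pointwise $2$-converse for elliptic curves with rational two-torsion}, preprints, 2026, github.com/openai/math.
\bibitem{pollack} A. Pollack, \emph{Automatic convergence for Siegel modular forms}, preprint, 2024; \emph{Automatic convergence for holomorphic modular forms}, arXiv:2603.00838.
\bibitem{rallis} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem{shahidi} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem{taylor} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).
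\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).
\bibitem{YZZbook} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, Princeton, 2013.
\bibitem{zywina} D. Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.
\end{thebibliography}

\end{document}
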